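\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Sn}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\BT}{\mathcal{BT}}
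\newcommand{\FG}{\mathcal{FG}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\et}{\mathrm{et}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator*{\colim}{colim}

\title{The range of the Hopkins--Gross formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hopkins and Gross identified the Brown--Comenetz dual of the $K(n)$-local sphere with a suspension of the determinant sphere when the prime $p$ is larger than about $n^2/2$. We prove that their formula holds whenever $p>2n$ and fails whenever $p<2n-1$. In particular, it can fail when the Morava stabilizer group has no $p$-torsion, as it does for $n=5$ and $p=7$.
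\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a height $n\geq 1$. Let $E_n$ be the Morava $E$-theory of the Honda formal group $\Gamma$ over $\F_{p^n}$, let $\Sn_n$ be the automorphism group of $\Gamma$, and let $\G_n$ be its extension by the Galois group. We write $\g$ for the adjoint representation of $\G_n$ on $\End(\Gamma)$. If $I$ denotes the Brown--Comenetz dual of the sphere, then the Gross--Hopkins dual of the $K(n)$-local sphere is $I_n=F(M_nS,I)$. Background on these objects can be found in \cite{BB}, \cite{Str} and \cite{BBGS}.

Hopkins and Gross \cite{HG} computed the Morava module of $I_n$. Their result gives a $K(n)$-local equivalence
\[
I_n\simeq \Sigma^{n^2-n}S\langle\det\rangle\otimes P_n,
\]
where $P_n$ is an invertible spectrum whose Morava module is that of the sphere. When $2p-2\geq\max\{n^2,2n+2\}$, every such spectrum is trivial. Outside this range, $P_n$ is a basic unknown of $K(n)$-local duality. Goerss and Henn \cite{GH} determined it for $n=2$ and $p=3$ using the duality resolution. The duality resolutions at $n=p=2$ of \cite{BG} and \cite{BBH} are a tool for studying the exotic Picard group in which it lies. At higher heights, $P_n$ has been approached through the finite subgroups of $\G_n$. That approach shows that $P_n$ is nontrivial if $n=p-1$ \cite{BBS,BGHS} or $p=2$ \cite{HLS}, but it gives nothing when $\G_n$ has no $p$-torsion.

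Our aim is to find the primes at which $P_n$ is trivial. The threshold is neither the quadratic bound above nor the bound $p=n+1$ beyond which torsion disappears.

\begin{theorem}\label{thm:main}
Let $n\geq 2$.
\begin{enumerate}
\item[(a)] If $p>2n$, then $I_n\simeq \Sigma^{n^2-n}S\langle\det\rangle$.
\item[(b)] If $p<2n-1$, then $I_n\not\simeq \Sigma^{n^2-n}S\langle\det\rangle$. For odd $p$, the spectrum $P_n$ is detected in the first possible group, $H^{2p-1}(\G_n,\pi_{2p-2}E_n)$.
\end{enumerate}
\end{theorem}

\begin{rem}
The case $p=2$ of (b) is due to Heard, Li and Shi \cite{HLS}. The theorem omits at most one prime at each height, namely $p=2n-1$. The formula fails there if $n=2$, by \cite{GH}. We do not decide the case $p=2n-1$ for $n\geq3$.
\end{rem}

The proof has two steps. The first is to express $P_n$ in terms of Clausen's $p$-adic $J$-homomorphism \cite{ClJ}, which assigns a sphere to a representation over $\Z_p$. The Dieudonn\'e module of $\Gamma$ is not such a representation, but together with its Frobenius it still defines a class $\nu$ in the $K(\Z_p)$-cohomology of $\G_n$. Write $\theta$ for the oriented part of the $J$-homomorphism and $\Th$ for the $K(n)$-local Thom spectrum. We show in Theorem~\ref{thm:P} that, for odd $p$,
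\begin{equation}\label{eq:P}
P_n\simeq \Th\big(\theta(\g)\otimes\theta(\nu)^{-1}\big).
\end{equation}
The term $\theta(\g)$ comes from the duality theorems of \cite{BGHS} and \cite{ClL}. To obtain the other term, we place the dual of $E_n$ in a family over the perfect moduli stack $\M_h$ of one-dimensional $p$-divisible groups of height $h$. Adding an \'etale summand changes this family by a known sphere. The following algebraic result shows that this property determines the family as $h\to\infty$. In its statement, $\FG$ is the stack of formal groups in characteristic $p$, $E$ is Lubin--Tate theory, and $Y$ is the identity component of $\Omega^\infty K(\Z_p)^\wedge_p$.

\begin{theorem}\label{thm:stable}
For $p$ odd and $t\geq0$, pullback and the class $\nu$ induce an equivalence
\[
R\Gamma(\FG,\omega^t)\otimes C^*(Y;\F_p)\longrightarrow \lim_h R\Gamma(\M_h,\pi_{2t}E/p).
\]
\end{theorem}

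The second step is to evaluate \eqref{eq:P}. The class $\nu$ is a power series in Chern classes $c_1,\dots,c_n$. For large $p$, the $J$-homomorphism sees only the products $c_ic_{i'}$ with $i+i'=p$, and there are none if $p>2n$. On the ordinary locus of Lubin--Tate space the \'etale part has rank $n-1$, so such a product appears there once $p\leq 2n-3$. We prove that it survives in the cohomology of $E_n$ by mapping Drinfeld's symmetric space to Lubin--Tate space in characteristic $p$.

This use of two towers in chromatic homotopy theory originates in \cite{BSSW}. The idea of using extensions of vector bundles on the Fargues--Fontaine curve in characteristic $p$ is taken from \cite{BMR}, which treats coheight one. The filtration of $L_{n-1}L_{K(n)}S$ constructed for $p>n+1$ in \cite{OAI} is related, but we do not use it.

\subsection*{Organization of the paper}
Section~\ref{sec:background} introduces the dualizing module and the class $\nu$. Section~\ref{sec:alg} contains the algebraic results, including Theorem~\ref{thm:stable}. In Section~\ref{sec:top} we establish \eqref{eq:P} and deduce Theorem~\ref{thm:main}.

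\section{Background}\label{sec:background}

Until the final proof, $p$ is odd. We write $S$ for the $p$-complete sphere, $\jj$ for its $K(1)$-localization, and $SW(R)$ for the spherical Witt vectors of a perfect $\F_p$-algebra $R$, with Frobenius $\varphi$. Tensor products of $p$-complete spectra are completed. Cohomology has coefficients in $\F_p$ unless we say otherwise, and is continuous for profinite groups.

\subsection{Stacks}
We use the flat topology on $\F_p$-algebras of bounded cardinality. Let $\BT_h$ be the stack of $p$-divisible groups of dimension one and height $h$. Write $\FG=[\Spec L/\mathcal A]$, where $L$ is the Lazard ring modulo $p$ and $\mathcal A$ is the group of coordinate changes. Let $\omega$ be the line bundle of invariant differentials.

Let $R_0=\overline\F_p[\![u_1,\dots,u_{h-1}]\!]$ be the deformation ring in characteristic $p$ of the connected group of height $h$. The map $\Spec R_0\to\BT_h$ is affine and faithfully flat \cite{Ill}, and $\Spec R_0\to\FG$ is flat by Landweber's criterion. Hence $\BT_h\to\FG$ is flat. Let $\M_h\to\cF$ be its perfection, that is, its inverse limit along Frobenius. These two stacks are presented by flat groupoids of perfect affine schemes, so sheaves on them can be specified on perfect rings.

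Let $\M_\infty$ be the colimit of the $\M_h$ along $G\mapsto G\oplus\Q_p/\Z_p$. Sections over $\M_\infty$ are thus the homotopy limit of the sections over the $\M_h$. The group $\Gamma$ defines a map
\[
\cH_n:=[\Spec\F_{p^n}/\G_n]\longrightarrow\M_n .
\]
For a profinite group $H$, we regard $BH$ as a stack over $\overline\F_p$. Then $\cH_n=B(\Sn_n\rtimes\widehat\Z)$.

For a $p$-complete spectrum $Z$, put $\underline Z(R)=(Z\otimes SW(R))^{h\varphi}$ and $Z^0(\X)=\pi_0R\Gamma(\X,\underline Z)$. If $Z$ has finitely generated homotopy groups, this is \'etale cohomology with coefficients in $Z$, by the Artin--Schreier sequence. A \emph{spherical fibration} on $\X$ is a suspension of a locally free $\underline S$-module of rank one. The oriented ones of dimension zero are classified by $(\Sigma sl_1S)^0(\X)$.

\subsection{Lubin--Tate theory and its dual}
Let $R$ be perfect and $G\in\M_h(R)$. Let $A=A(R,G)$ be the universal deformation ring of $G$, and let $\fa$ be the kernel of $A\to R$. Locally on $R$, we have $A\cong W(R)[\![u_1,\dots,u_{h-1}]\!]$. Lurie constructs a spectral deformation ring $A^{\mathrm{un}}$ with $\pi_0A^{\mathrm{un}}=A$ \cite[Thm.~3.4.1]{Lur}. Let $E=E(R,G)$ be the $\fa$-completion of its orientation classifier. This is an $\mathbb E_\infty$-algebra over $SW(R)$, functorial in $(R,G)$.

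\begin{lemma}
The ring $E$ is even, with $\pi_0E=A$ and $\pi_{2t}E=\omega^t$.
\end{lemma}
\begin{proof}
The construction commutes with completed base change along $SW(R)\to SW(R')$. So we can work flat locally and assume that $G$ is pulled back from $R_0$. The induced map $R_0\to A/p$ takes a $p$-basis to a $p$-basis, by the Kodaira--Spencer isomorphism. It is therefore relatively perfect, and it is flat because $R_0$ is regular \cite{Kato}. By \cite[Thm.~5.2.5]{Lur}, it lifts to a $p$-completely flat algebra $B$ over the spectral deformation ring of $R_0$, with trivial completed cotangent complex. The map $B\to A^{\mathrm{un}}$ is an isomorphism on $\pi_0$ and on completed cotangent complexes, so it is an equivalence. Orientation classifiers commute with base change, and the assertion holds for $R_0$ by \cite[Thm.~6.0.3]{Lur}.
\end{proof}

A \emph{line} on a stack $\X$ over $\M_h$ is a compatible family of invertible $E(R,G)$-modules. An \emph{orientation} of a line $\cL$ is an isomorphism $\pi_*\cL\cong\pi_*E$. Oriented lines are classified by $\pi_{-1}R\Gamma(\X,sl_1E)$.

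The functor $E$ takes the \v Cech nerve of $\Spec\F_{p^n}\to\cH_n$ to the $K(n)$-local Amitsur complex of $E_n$. By descent \cite{Mat}, lines on $\cH_n$ are the same as invertible $K(n)$-local spectra. For a spherical fibration $\xi$ on $\cH_n$, we let $\Th(\xi)$ be the spectrum corresponding to $E\otimes\xi$.

A \emph{lattice} is a free $\Z_p$-module $V$ of finite rank $r$. Let $S^V=S[BV]^{hBV}$ be the dualizing spectrum of the $p$-adic torus $BV$. It is the top cell of $BV$, an $r$-sphere with homology $\det V$. The tower $\{B(V/p^k)\}$ makes the action of $GL(V)$ on it continuous.

Let $M=M(G)$ be the contravariant Dieudonn\'e module, with Frobenius $F$. Since $G$ has dimension one, the equation $Fx=px$ defines a $\Z_p$-local system $\delta\subset\det M$ of rank one. Our main object is the \emph{dualizing module}
\[
\D(R,G)=\Hom_{SW(R)}\big(\Gamma_\fa E,\;I\otimes SW(R)\big),
\]
where $\Gamma_\fa$ is local cohomology.

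\begin{lemma}\label{lem:D}
We have:
\begin{enumerate}
\item[(a)] $\D$ is a line on $\M_h$, and $\pi_*\Sigma^h\D\cong\delta^{-1}\otimes\pi_*E$.
\item[(b)] Let $\Lambda$ be a lattice and $G'=G\oplus(\Lambda\otimes\Q_p/\Z_p)$. Let $i\colon E(R,G')\to E(R,G)$ classify the split deformation. There is an equivalence
\[
i^*\D(R,G')\otimes S^{\Lambda^\vee}\simeq\D(R,G),
\]
natural in $(R,G)$ and in $\Lambda$, and compatible with direct sums of lattices.
\item[(c)] $H^0(\M_h,A)=\Z_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The spectrum $\F_p$ has finite skeleta and $I$ is bounded above. Hence $\Hom_{SW(R)}(R,I\otimes SW(R))=R$. Write $\Gamma_\fa E$ as the colimit of the modules $\Sigma^{-h}E/(p^k,u_1^k,\dots,u_{h-1}^k)$ and use their Postnikov filtrations. We find that $\pi_*\D$ is the dual of $\pi_{-*}\Gamma_\fa E$ with values in $W(R)\otimes\Q_p/\Z_p$. The residue pairing then gives
\[
\pi_*\D=\Sigma^h\,\Omega^{h-1}_{A/W(R)}\otimes_A\pi_*E,
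\]
compatibly with base change in $R$.

The remaining computation is that of \cite{HG}, done in a family. Let $\widetilde M$ be the value on $A$ of the Dieudonn\'e crystal of the universal deformation. The Kodaira--Spencer isomorphism $\Omega^1=\omega\otimes\omega_{G^\vee}$ and the Hodge filtration give $\Omega^{h-1}=\omega^h\otimes(\det\widetilde M)^{-1}$. The pair $(\det\widetilde M,F/p)$ is a unit root crystal. So sections of $\delta$ extend uniquely to horizontal sections, and $\det\widetilde M=\delta\otimes A$.

(b) Write $E'=E(R,G')$ and $T=B\Lambda^\vee$. Push out the extension $\Lambda\to\Lambda[1/p]\to\Lambda\otimes\Q_p/\Z_p$ along maps $\Lambda\to\widehat G$. This gives a map from $\Hom(\Lambda,\widehat G)$ to the deformation space of $G'$, over that of $G$. The orientation identifies $\Hom(\Lambda,\widehat G)$ with $\Spf E^{BT}$, so we obtain a natural map $E'\to E^{BT}$. On $\pi_0$ it is the isomorphism given by Serre--Tate coordinates \cite{Mes}, so it is an equivalence.

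The collapse map $T\to *$ induces the transfer
\[
E\otimes S^{\Lambda^\vee}=E[T]^{hT}\longrightarrow E^{hT}=E'.
\]
This is $E'$-linear when $E'$ acts on the source through $i$. In rank one it is, up to a unit, the boundary map for the cofiber sequence $\Sigma^{-2}E'\to E'\to E$ of a coordinate. In general it is a tensor product of such maps. Apply local cohomology and dualize. We get a map $\D(R,G')\otimes S^{\Lambda^\vee}\to\D(R,G)$ whose adjoint is the required equivalence. It is compatible with direct sums because the collapse map of $T\times T'$ is the product of those of $T$ and $T'$.

(c) The generic point of $\Spec R_0$ is ordinary. So a section is determined by its value on $\mu_{p^\infty}\oplus(\Q_p/\Z_p)^{h-1}$ over $\F_p$. The deformation ring there is $\Z_p[\![\Z_p^{h-1}]\!]$. The group $\mathrm{Aut}(\mu_{p^\infty})$ acts on $\Z_p^{h-1}$ by scaling, and only the constants are invariant.
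\end{proof}

\subsection{The $J$-homomorphism}\label{sec:J}
The functor $V\mapsto S^V$ is symmetric monoidal. It induces a map $J\colon K(\Z_p)\to\pic(S)$ which is the identity on $\pi_1=\Z_p^\times$. Up to sign, this is the map of \cite{ClJ}. For $\chi$ of rank one put $S\langle\chi\rangle=\Sigma^{-1}S^\chi$. This is multiplicative in $\chi$, because $BSL_1S$ is $(2p-3)$-connected and $\Z_p^\times\times\Z_p^\times$ has cohomological dimension two. For $V$ of rank $r$, define the oriented spherical fibration
\[
\theta(V)=\Sigma^{-r}S^V\otimes S\langle\det V\rangle^{-1}.
\]

The space $Y$ is the identity component of $\Omega^\infty TC(\Z_p)$, and it is the limit of the corresponding spaces for the rings $\Z/p^k$ \cite{HM}. Its homotopy groups are finitely generated over $\Z_p$. Together with homological stability \cite{vdK}, this gives
\begin{equation}\label{eq:Y}
H^s(Y)\cong H^s(GL_r(\Z_p))\qquad\text{for } r\gg s.
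\end{equation}
So the $\theta(V)$ assemble to a class $\theta\colon Y\to BSL_1S$. By its definition, $Y$ also has the mod $p$ homology of the discrete group $GL_\infty(\Z_p)$. Since $BSL_1S$ has finite homotopy groups, a class $Y\to BSL_1S$ is determined by its restrictions to the discrete groups $GL_r(\Z_p)$.

Let $\K=L_{K(1)}K(\Z_p)=L_{K(1)}K(\Q_p)$. Rezk's logarithm \cite{Rez} identifies $L_{K(1)}gl_1S$ with $\jj$, so $J$ induces $J_1\colon\K\to\Sigma\jj$. His formula for the logarithm has two consequences. First, it is $\frac1p\log x^{p-1}$ on $\pi_0$, so $J_1$ takes $u=1+p\in\pi_1\K$ to a generator and is split surjective. Second, the map
\begin{equation}\label{eq:range}
\Sigma sl_1S\longrightarrow\tau_{\geq2}\Sigma\jj
\end{equation}
is an isomorphism on homotopy groups in degrees less than $2p(p-1)-1$.

As an $H$-space, $\Omega^\infty\Sigma\jj$ is the product of $\Z_p$, a $p$-complete circle and $\Omega^\infty\tau_{\geq2}\Sigma\jj$. For $x\in\K^0(\X)$, let $\bar\theta(x)$ be the last component of $J_1(x)$. Let
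\[
q(x)\in H^{2p-2}(\X)
\]
be the image of $\bar\theta(x)$ under the projection to the bottom homotopy group. Both $\bar\theta$ and $q$ are additive and natural. Both vanish on classes pulled back from a stack of cohomological dimension at most two. On $Y$, the class $\bar\theta$ is the image of $\theta$ under \eqref{eq:range}.

By \cite{Tho}, $\K$ is the \'etale $K$-theory of $\Q_p$. It has a multiplicative spectral sequence $H^s(\Q_p,\Z_p(i))\Rightarrow\pi_{2i-s}\K$, concentrated in $s\leq2$. The Adams operations in $\mu_{p-1}$ split $\K$ into summands $\K^{(i)}$ for $i\in\Z/(p-1)$, and we call $i$ the \emph{weight}.

\begin{lemma}\label{lem:weights}
Let $i,i'\not\equiv0,1$ and $i''\not\equiv1$ modulo $p-1$. Every map $\K^{(i)}\to\Sigma\jj$ is null, and so is every map $\K^{(i)}\otimes\K^{(i')}\to\K^{(i'')}$.
\end{lemma}
\begin{proof}
There is an equivalence $\K\simeq\jj\oplus\Sigma\jj\oplus\Sigma KU_p$ \cite[\S13]{DM}. The group $\pi_1\K$ has weight $1$, and $\pi_0\K$ has weights $0$ and $1$. So $\K^{(i)}$ and $\K^{(i')}$ are retracts of $\Sigma KU_p$, while $\K^{(i'')}$ is a retract of $\jj\oplus\Sigma KU_p$. The spectrum $KU_p\otimes KU_p$ is a completed sum of copies of $KU_p$. The claims now follow by parity, since $F(KU_p,KU_p)$ is even and $F(KU_p,\jj)\simeq\Sigma^{-1}KU_p$.
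\end{proof}

\subsection{The class of the Dieudonn\'e module}
The perfect rings on which $\varphi-1$ is surjective form a basis for the topology. For such a ring $R$ there is a natural equivalence
\begin{equation}\label{eq:TC}
TC(W(R))^{h\varphi}\simeq\underline{TC(\Z_p)}(R).
\end{equation}
Indeed, $THH(W(R))=THH(\Z_p)\otimes SW(R)$ and $SW(R)^{h\varphi}=SW(R^\varphi)$. So the left side is $TC(W(R^\varphi))$. The ring $R^\varphi$ is a filtered colimit of finite products of copies of $\F_p$, and $TC/p$ commutes with filtered colimits \cite{CMM}.

Consider the direct sum $K$-theory of $p$-divisible groups over $R$. Let $K'(R)$ be the connective cover of the fiber of its dimension map to $H^0(\Spec R,\Z)$. There is a natural exact sequence
\[
0\to\varphi^*M(G)\xrightarrow{F}M(G)\to N(G)\to0,
\]
where $N(G)$ is a projective $R$-module of rank $\dim G$. By additivity, $[M]-\varphi[M]$ is homotopic to the image of $[N]$ under the transfer $TC(R)\to TC(W(R))$. The spectrum $TC(R)$ has no homotopy in positive degrees, and $[N]\colon K'(R)\to TC(R)$ is zero on $\pi_0$. So $[N]$ has a contractible space of nullhomotopies. We obtain a natural map of spectra $K'(R)\to TC(W(R))^{h\varphi}$.

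For $G\in\M_h(R)$, let $\nu(G)$ be the image of $[G]-[\mu_{p^\infty}]-(h-1)[\Q_p/\Z_p]$. By \eqref{eq:TC}, this defines a map $\nu\colon\M_\infty\to\underline Y$. If $\Lambda$ has rank $r$, then
\begin{equation}\label{eq:add}
\nu\big(G\oplus(\Lambda\otimes\Q_p/\Z_p)\big)=\nu(G)+[\Lambda^\vee]-r .
\end{equation}

We have $L_{K(1)}K(W(R))=L_{K(1)}K(W(R)[1/p])$ by \cite{BCM}. So the trace and \eqref{eq:TC} assign to every $F$-isocrystal $N$ on $\X$ a class $[N]\in\K^0(\X)$, compatibly with sums and tensor products. The image of $\nu$ in $\K^0$ is $[M]-[M(\mu_{p^\infty})]-(h-1)$, since $TC(R)$ is $K(1)$-acyclic. In particular, $\bar\theta(\nu)=\bar\theta(M)$.

Over $\overline\F_p$ we write $[M(\mu_{p^\infty})]=1+b$. The class $b\in\pi_0\K$ has rank zero, so it lies in $H^2(\Q_p,\Z_p(1))$. Thus $b$ has weight one and $b^2=bu=0$.

\begin{lemma}\label{lem:chern}
Let $\X=BH$ have finite cohomological dimension, and let $N$ be an $F$-isocrystal of rank $m$ on $\X$. The assignment $\rho\mapsto[\rho(N)]$ on representations of $GL_m$ extends to a continuous $\mu_{p-1}$-equivariant ring homomorphism
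\[
KU_p^0(BU(m))\longrightarrow\K^0(\X).
\]
\end{lemma}
\begin{proof}
The stack $\X$ is presented by the rings $R=C(H^k,\overline\F_p)$ of locally constant functions. For these rings the trace $K(W(R))\to TC(W(R))$ is a $p$-adic equivalence \cite{CMM}. By the Gabber--Fujiwara theorem, the \'etale cohomology of $W(R)[1/p]$ with finite coefficients consists of the locally constant functions from $H^k$ to that of $W(\overline\F_p)[1/p]$. Hence
\[
\underline\K(R)\simeq K^{\et}(W(R)[1/p])^{h\varphi},
\]
where $K^{\et}$ is cohomology with coefficients in $KU_p$ twisted by the cyclotomic character.

So $\K^0(\X)$ is the \'etale $K$-theory of a stack over $\Q_p$ on which $N$ is a vector bundle. The Adams operations act on $K^{\et}$, and they have the usual effect on vector bundles by the splitting principle. The augmentation ideal of the representation ring acts nilpotently, because the cohomological dimension is finite.
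\end{proof}

We use the following coordinates. For a line bundle $e^z$, its component of weight one is
\[
\tau=\sum_{k\equiv1\ (p-1)}z^k/k!,
\]
which is a coordinate on $\widehat\G_m$. Let $c_i$ be the elementary symmetric functions of the values $\tau_1,\dots,\tau_m$ on the Chern roots, and let $d$ be the value of $\tau$ on the determinant. Then
\[
KU_p^0(BU(m))=\Z_p[\![d,c_2,\dots,c_m]\!].
\]
The class $d$ has weight one. The class $c_i$ has weight $i$, and its image is detected by the $i$th \'etale Chern class of $N$.

\section{Algebraic results}\label{sec:alg}

\subsection{Summary of results}
Besides Theorem~\ref{thm:stable}, we prove two statements. Put $r=n-1$, and map $BGL_r(\Z_p)$ to $\M_n$ by $\Lambda\mapsto\mu_{p^\infty}\oplus(\Lambda\otimes\Q_p/\Z_p)$. Let $\beta$ be the mod $p$ Bockstein.

\begin{theorem}\label{thm:classes}
Let $n\geq2$, and let $M$ be the Dieudonn\'e isocrystal on $\M_n$.
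\begin{enumerate}
\item[(a)] If $p>2n$, then $\bar\theta(M)$ and $\bar\theta(\End M)$ vanish on $\cH_n$.
\item[(b)] If $p<2n-1$, then the restriction of $q(\End M)-q(M)$ to $BGL_r(\Z_p)$ is not in the image of $\beta$.
\end{enumerate}
\end{theorem}

Let $\partial\colon H^s(\G_n,\pi_*E_n/p)\to H^{s+1}(\G_n,\pi_*E_n)$ be the connecting homomorphism.

\begin{theorem}\label{thm:detect}
Let $n\geq2$ and $w\in H^{2p-2}(\M_n)$. If the restriction of $w$ to $BGL_r(\Z_p)$ is not in the image of $\beta$, then $\partial(v_1w)\neq0$ in $H^{2p-1}(\G_n,\pi_{2p-2}E_n)$.
\end{theorem}

\subsection{The stable cohomology of $\M_h$}
We fix $t\geq0$ and compare the deformations of a $p$-divisible group with those of its formal group.

Let $\widehat G$ be a formal group over an $\F_p$-algebra $B$. Consider the category of $B$-algebras $B'$ equipped with an ideal $\mathfrak b$ such that $\mathfrak b^l=0$, and with a lift to $B'$ of $\widehat G_{B'/\mathfrak b}$. Let $\cC_l(B,\widehat G)$ be the homotopy limit of the sections of $\omega^t$ over this category.

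Suppose that $\widehat G$ has a coordinate. Since coordinates lift, the limit is computed by the cosimplicial free $B$-module
\[
(B\otimes L\otimes\cO(\mathcal A)^{\otimes\bullet})/\mathfrak d^l,
\]
where $\mathfrak d$ is the kernel of the augmentation to $B$ given by $\widehat G$. Thus $\cC_l$ is a complex on $\FG$, locally represented by free modules in nonnegative degrees.

For a $p$-divisible group, the analogous category has an initial object, so the same construction gives a vector bundle $\cP_l$ on $\BT_h$. On $\M_h$ we have $\cP_l=\pi_{2t}E/(p,\fa^l)$. There is a natural map $\cC_l\to\cP_l$. It is an equivalence over any base on which $G=\widehat G$, because the two categories then agree.

\begin{lemma}\label{lem:formal}
The map $R\Gamma(\FG,\omega^t)\to\lim_lR\Gamma(\cF,\cC_l)$ is an equivalence.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the category of $\F_p$-algebras with nilpotent nilradical and perfect reduced quotient. Each of these is uniquely an augmented algebra over its reduced quotient. So the target is the cohomology of $\omega^t$ on the restriction of $\FG$ to $\mathcal I$.

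The stack $\FG$ is the realization of the stacks $[\Spec C/\G_m]$, where $C$ runs through the graded rings $\pi_{2*}(MU^{\otimes k})/p$ for $k\geq1$. It suffices to show that on $\mathcal I$ the cohomology of $\cO(t)$ on $[\Spec C/\G_m]$ is the homogeneous part $C_t$.

On $\mathcal I$, the scheme $\Spec C$ is the colimit of the spectra of $(C_{\perf}\otimes C)/\mathfrak d^l$. Here $\mathfrak d$ is generated by the elements $x\otimes1-1\otimes x$, where $x$ is a polynomial generator of $C$. Similarly, $\G_m=\G_m^{\perf}\times\mu_{p^\infty}$ on $\mathcal I$. The first factor acts diagonally on $C_{\perf}\otimes C$, and the second acts on $C$ alone.

Taking cohomology for $\G_m^{\perf}$ extracts the part of total degree $t$. The generators of $\mathfrak d$ have degree at least one, so for $l>t$ this part is
\[
\bigoplus_{i=0}^t(C_{\perf})_{t-i}\otimes C_i .
\]
After the twist by $\cO(t)$, the group $\mu_{p^\infty}$ acts on the $i$th summand through the character $i-t$. For $p^k>t$, the cohomology of $\mu_{p^k}$ with these coefficients is the summand $i=t$, which is $C_t$.
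\end{proof}

\begin{lemma}\label{lem:betley}
Let $T$ be a polynomial functor of degree at most $e$ from lattices to $\F_p$-vector spaces, with $T(0)=0$. Then $H^s(GL_r(\Z_p),T(\Z_p^r))=0$ once $r$ exceeds a bound depending only on $s$ and $e$.
\end{lemma}
\begin{proof}
A polynomial map of degree at most $e$ with values in an $\F_p$-vector space is periodic modulo $p^k$ when $p^k>e$. So $T$ factors through free $\Z/p^k$-modules for all large $k$. The group $H^s(GL_r(\Z/p^k),T)$ is dual to the homology with coefficients in the polynomial functor $\Lambda\mapsto T(\Lambda^\vee)^\vee$. This homology is stable in a range which depends only on $e$ and on the stable rank of the ring \cite{vdK}. Betley's theorem \cite[Thm.~4.2]{Bet} says that the stable homology of general linear groups over a commutative ring, with coefficients in a polynomial functor vanishing at zero, is zero. Now take the colimit over $k$.
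\end{proof}

\begin{lemma}\label{lem:range}
Fix $l$ and $s$. For $h$ sufficiently large, the cone of
\[
R\Gamma(\cF,\cC_l)\otimes C^*(Y)\longrightarrow R\Gamma(\M_h,\cP_l)
\]
has no cohomology in degrees less than $s$.
\end{lemma}
\begin{proof}
By flat descent and flat base change, it suffices to prove this after pullback to the atlas $\Spec L_{\perf}$ of $\cF$. Let $Q$ be the cone there. Since $\M_h\to\cF$ is flat, both sides are represented by complexes of flat modules in nonnegative degrees. The sequence $v_1,v_2,\dots$ is regular, so the local cohomology of $Q$ at $(v_1,\dots,v_{s+1})$ vanishes in degrees less than $s$. By the fiber sequences for local cohomology, it remains to treat
\[
Q\otimes B,\qquad B=L_{\perf}/(v_1,\dots,v_{k-1})[v_k^{-1}],\qquad 1\leq k\leq s+1 .
\]

Over $B$, the formal group $\widehat G$ and all its Frobenius roots $\widehat G^{(1/p^i)}$ are $p$-divisible groups of height $k$. Over any $B$-algebra, a $p$-divisible group of height $h$ with one of these formal groups is an extension of an \'etale group of height $h-k$ by it \cite{Mes}. Such an extension is split flat locally. Therefore
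\[
\M_h\times_\cF\Spec B=B\big(\Hom(\Lambda,H)\rtimes GL(\Lambda)\big),\qquad \Lambda=\Z_p^{h-k},
\]
where $H=\lim_iT_p\widehat G^{(1/p^i)}$ is a flat affine commutative group scheme over $B$.

The functor $\Lambda\mapsto H^a(\Hom(\Lambda,H),\cO)$ is polynomial of degree at most $a$. Indeed, by the Eilenberg--Zilber theorem, its $e$th cross effect is the cohomology of a tensor product of $e$ reduced cobar complexes, each of which starts in degree one. For $a>0$, this functor vanishes at zero.

On this stack, $\cC_l$ is the vector bundle $\cP_l(\widehat G)$, pulled back from $B$. There is an exact sequence
\[
0\to\omega\otimes\omega_{\widehat G^\vee}\to\omega\otimes\omega_{G^\vee}\to\omega\otimes\Lambda\to0,
\]
whose middle term is $\fa/(p,\fa^2)$. It shows that $\cP_l(G)/\cP_l(\widehat G)$ has a finite filtration with quotients $N\otimes\Sym^i\Lambda$. Here $0<i<l$, and $N$ is a finite projective $B$-module.

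Apply the Hochschild--Serre spectral sequence and Lemma~\ref{lem:betley}. In a range which grows with $h$, the cohomology of $\cP_l(G)$ is $\cP_l(\widehat G)\otimes H^*(GL(\Lambda))$. The isomorphism is given by restriction to the split extensions, that is, to $\Spec B\times BGL(\Lambda)$.

On the split extensions, $\nu$ is given by \eqref{eq:add}. Classes of positive degree on $\Spec B$ vanish in coherent cohomology. So in this range our map is the tensor product of $\cP_l(\widehat G)$ with the isomorphism \eqref{eq:Y}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take the limit over $h$ in Lemma~\ref{lem:range}, and then the limit over $l$. The latter commutes with the tensor product, because $H^*(Y)$ is of finite type and all the complexes lie in nonnegative degrees. Lemma~\ref{lem:formal} identifies the source.
\end{proof}

\subsection{The characteristic classes}

\begin{proof}[Proof of Theorem~\ref{thm:classes}(a)]
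Since $p>2n\geq4$, the stack $\cH_n$ has finite cohomological dimension. Apply Lemma~\ref{lem:chern} to $M$. By Lemma~\ref{lem:weights}, we have $c_ic_{i'}=0$ for $2\leq i,i'\leq n$, because $4\leq i+i'\leq p-1$. For the same reason $d^2c_i=0$, as $d^2$ has weight two. So the image of $KU_p^0(BU(n))$ is spanned by the classes $d^k$, $c_i$ and $dc_i$.

The classes $c_i$ and $dc_i$ have weights between $2$ and $p-2$, so they are killed by $J_1$. We have $\det M=\delta\otimes M(\mu_{p^\infty})$. Hence the powers of $d$ are pulled back from $B(\Z_p^\times\times\widehat\Z)$, which has cohomological dimension two, and they are killed by $\bar\theta$. Thus $\bar\theta(\rho(M))=0$ for every representation $\rho$ of $GL_n$.
\end{proof}

For part (b) we need to know that certain products of Chern classes are nonzero modulo $p$. For $2\leq i\leq p-2$, the groups $H^0(\Q_p,\F_p(i))$ and $H^2(\Q_p,\F_p(i))$ vanish, and $H^1(\Q_p,\Z_p(i))$ is free of rank one. After choosing a generator, the $i$th \'etale Chern class of the standard representation of $SL_m(\Z_p)$ becomes a class
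\[
x_i\in H^{2i-1}(SL_m(\Z_p),\Z_p).
\]

\begin{lemma}\label{lem:top}
For $2\leq m\leq p-2$, the product $x_2\cdots x_m$ generates the group $H^{m^2-1}(SL_m(\Z_p),\Z_p)\cong\Z_p$.
\end{lemma}
\begin{proof}
The group has no $p$-torsion, so it is an orientable Poincar\'e duality group of dimension $m^2-1$. Use Lazard's isomorphism to identify its rational cohomology with that of $\mathfrak{sl}_m(\Q_p)$. Let $y_i$ be the primitive class obtained by suspending the $i$th Chern class.

Huber and Kings \cite[Thm.~1.3.2]{HK} show that the Bloch--Kato exponential takes $y_i$ to the \'etale Chern class. We need this only modulo decomposables and up to a unit. By \cite[\S4]{BK}, we have $H^1(\Q_p,\Z_p(i))=\exp(p^i\Z_p)$. So $x_i$ is a unit multiple of $p^{-i}y_i$ modulo decomposables. By the volume formula of \cite{Mac}, the product $y_2\cdots y_m$ is $\pm\prod(i-1)!$ times a generator $\mathrm{vol}$ of $\det\mathfrak{sl}_m(\Z_p)^\vee$. Therefore, up to a unit,
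\[
x_2\cdots x_m=p^{1-m(m+1)/2}\,\mathrm{vol}.
\]

The first congruence subgroup is uniform, with Lie lattice $p\,\mathfrak{sl}_m(\Z_p)$. Lazard's isomorphism is integral for such groups \cite{HKN}, so its top cohomology is generated by $p^{1-m^2}\mathrm{vol}$. Restriction to it in the top degree is multiplication by its index, which has valuation $m(m-1)/2$. So the top cohomology of $SL_m(\Z_p)$ is generated by $p^{1-m^2+m(m-1)/2}\mathrm{vol}$. The two exponents agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}(b)]
Put $w=q(\End M)-q(M)$ and $m=(p+1)/2$. The hypothesis says that $m\leq r$. On $BGL_r(\Z_p)$ we have
\begin{equation}\label{eq:ord}
[M]=1+b+[\Lambda^\vee],\qquad [\End M]=[\End(\Lambda\oplus\Z_p)]+b\,([\Lambda]-[\Lambda^\vee]).
\end{equation}
It suffices to find a subgroup on which $w$ is not a Bockstein.

\emph{The case $p\geq5$.} We restrict to $SL_m(\Z_p)$ and apply Lemma~\ref{lem:chern} to its standard representation. Note that $3\leq m\leq p-2$ and that $d=0$. By Lemma~\ref{lem:weights}, the product $c_ic_{i'}$ vanishes unless $i+i'=p$. It follows that all triple products vanish. So the image of $\Z_p[\![c_2,\dots,c_m]\!]$ is spanned by $1$, the $c_i$, and $c_{m-1}c_m$.

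The same lemma shows that $J_1$ kills $c_i$ and $bc_i$. It also gives $(bc_{m-1})c_m=0$, since both factors have weight $m$. Hence, for any representation $\rho$ of $SL_m$,
\[
q(b[\rho])=0\qquad\text{and}\qquad q(\rho)=\lambda(\rho)\,q(c_{m-1}c_m),
\]
where $\lambda(\rho)$ is the coefficient of $c_{m-1}c_m$ in the power series of $\rho$. This monomial has odd weight, so $\lambda(\rho^\vee)=-\lambda(\rho)$. In particular, $\lambda$ vanishes on the self-dual representation $\End(\Lambda\oplus\Z_p)$. By \eqref{eq:ord},
\[
w=\lambda(\Lambda)\,q(c_{m-1}c_m).
\]

We claim that $\lambda(\Lambda)$ is a unit. The monomial $c_{m-1}c_m$ has weight one, and the component of weight one of $[\Lambda]$ is $\sum\tau_a$, up to a constant. We have $z=\tau-\tau^p/p!+O(\tau^{2p-1})$, and $\sum z_a=0$ on $BSU(m)$. So
\[
\sum\tau_a=\frac1{p!}\sum\tau_a^p+(\text{terms of degree at least }2p-1).
\]
By Newton's identities, the coefficient of $c_{m-1}c_m$ in $\sum\tau_a^p$ is $-p$. Thus $\lambda(\Lambda)=-1/(p-1)!$.

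In the Atiyah--Hirzebruch spectral sequence for $\K$, the class $c_i$ is detected by $x_i$ times a generator of $\pi_{2i-1}\K=H^1(\Q_p,\Z_p(i))$. By local Tate duality, the product of these generators for $i=m-1$ and $i=m$ generates
\[
\pi_{2p-2}\K=H^2(\Q_p,\Z_p(p))\cong\Z/p .
\]
Since $J_1$ is split surjective, it is an isomorphism on this group. So $w$ is a unit multiple of $x_{m-1}x_m$. If this were a Bockstein, then so would be its product with the integral class $x_2\cdots x_{m-2}$. That contradicts Lemma~\ref{lem:top}.

\emph{The case $p=3$.} Here $r\geq2$. We restrict to the group $(1+3\Z_3)\times C_3$, acting by multiplication on the first summand of $\Lambda=\Z_3[\zeta_3]\oplus\Z_3^{r-2}$. Let $\sigma$ be the stable cohomotopy class of the circle $B(1+3\Z_3)$. Let $x\in S^0(BC_3)$ be the class of the free orbit minus $3$. Then
\[
[\Lambda]=r+x+\sigma u(2+x),\qquad[\Lambda^\vee]=r+x-\sigma u(2+x).
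\]
As $\sigma^2=bu=0$, equation \eqref{eq:ord} gives $[\End M]=(n+x)^2$. So $w=w'+q(\sigma ux)$, with $w'\in H^4(C_3)$.

Now $J_1(\sigma ux)$ is a unit multiple of $\sigma x$. By the Kahn--Priddy theorem, $x$ is detected by a nonzero class $a\in H^3(C_3,\pi_3S)$. Thus $w=w'\pm\sigma a$. It follows that $\beta w=\mp\sigma\beta a\neq0$, so $w$ is not a Bockstein.
\end{proof}

\subsection{Detection on Drinfeld space}
Let $C=\mathbb C_p$ and $\Lambda=\Z_p^r$. Let $\Omega=\Omega^r\subset\Lambda\otimes\mathbb A^1_C$ be the open analytic subspace on which $1,z_1,\dots,z_r$ are linearly independent over $\Q_p$. This is Drinfeld's symmetric space. The group $U=\Lambda\otimes\Q_p$ acts on it by translation. Put
\[
Q=U\rtimes GL_r(\Z_p),\qquad Q_k=p^{-k}\Lambda\rtimes GL_r(\Z_p).
\]
We regard $[\Omega/Q]$ as a v-stack, with tilted structure sheaf $\cO^\flat$.

\begin{lemma}\label{lem:inj}
The map $H^s(GL_r(\Z_p))\to H^s([\Omega/Q],\cO^\flat)$ is injective for $s\leq2p-2$.
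\end{lemma}
\begin{proof}
Let $V_r=R\Gamma_c(\Omega^r,\F_p)[2r]$. This is a complex of smooth representations of $Q$, and extension by zero to $\mathbb P^r_C$ gives a trace map $\mathrm{tr}\colon V_r\to\F_p$. For a complex $V$ of smooth representations, put
\[
H_*(Q,V)=\colim_k\Tor_*^{\F_p[\![Q_k]\!]}(\F_p,V),
\]
and define the homology of $U$ in the same way. The $k$th term is dual to $\Ext^*_{Q_k}(V,\F_p)$. The homology of $\Q_p$ with trivial coefficients is $\F_p$ in degree zero. With coefficients in the compactly supported functions $C_c(\Q_p)$, it is one-dimensional in degree one, and the scalars $\mu_{p-1}$ act on it by a faithful character $\eta$.

\emph{Step 1: the trace is onto on homology in degrees $s\leq 2p-2$.} As in Orlik's method \cite{Orl}, we compute by excision along rational linear subspaces. The complement of $\Omega^r$ in $\Omega^{r-1}\times\mathbb A^1$ is the closed subset on which $z_r=a_0+\sum_{i<r}a_iz_i$ with $a_i\in\Q_p$. It is isomorphic to $\Omega^{r-1}\times\Q_p^r$. Since $R\Gamma_c(\mathbb A^1,\F_p)=\F_p[-2]$ over every geometric point \cite{Ber}, we get a triangle
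\[
V_r\longrightarrow V_{r-1}\longrightarrow V_{r-1}\otimes C_c(\Q_p^r)[2],
\]
equivariant for $U\rtimes\mu_{p-1}$. Translation in $z_r$ moves only $a_0$, and $a_1,\dots,a_{r-1}$ are fixed by the whole group. Take homology for translation in $z_r$ first, and then for the other translations. The last term of the triangle becomes
\[
H_*(\Q_p^{r-1},V_{r-1})\otimes C_c(\Q_p^{r-1})\otimes\eta\,[3].
\]
By induction on $r$, the homology $H_*(U,V_r)$ lies in even nonnegative degrees, the trace identifies $H_0$ with $\F_p$, and $\mu_{p-1}$ acts on $H_{2i}$ by $\eta^i$.

The group $\mu_{p-1}$ is central in $GL_r(\Z_p)$. So in the spectral sequence
\[
H_a(GL_r(\Z_p),H_{a'}(U,V_r))\Longrightarrow H_{a+a'}(Q,V_r),
\]
the rows $0<a'<2p-2$ vanish. Hence $H_s(Q,V_r)\to H_s(GL_r(\Z_p),\F_p)$ is onto for $s\leq2p-2$.

\emph{Step 2: passage to $\cO^\flat$.} Let $c\in H^s(GL_r(\Z_p))$ be nonzero, with $s\leq2p-2$. For a quasi-compact open $j\colon\cU\subset\Omega$, put $V_\cU=R\Gamma(\mathbb P^r_C,j_!\F_p)[2r]$. Then $V_r$ is the colimit of the $V_\cU$. By Step 1, there are an integer $k$ and a $Q_k$-stable $\cU$ such that
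\[
c\circ\mathrm{tr}\neq0\quad\text{in }\Ext^s_{Q_k}(V_\cU,\F_p).
\]

Suppose that $c$ vanishes in $H^s([\Omega/Q],\cO^\flat)$. The stack $[\cU/Q_k]$ is quasi-compact and quasi-separated, so a power of $p^\flat$ kills the image of $c$ in $H^s([\cU/Q_k],\cO^{\flat+})$. Frobenius is an automorphism of this group which fixes $c$. So every positive fractional power of $p^\flat$ kills it. Thus $c$ is almost zero in
\[
H^s([\cU/Q_k],\cO^+/p)=\Ext^s_{[\mathbb P^r/Q_k]}(j_!\F_p,\cO^+/p).
\]

Now push forward to $BQ_k$. Scholze's comparison theorem \cite[Thm.~5.1]{Sch} says that $R\Gamma(\mathbb P^r_C,\F_p)\otimes\cO_C/p\to R\Gamma(\mathbb P^r_C,\cO^+/p)$ is an almost isomorphism. It follows that $c\circ\mathrm{tr}$ is almost zero in
\[
\Ext^s_{Q_k}(V_\cU,\cO_C/p)=\Hom\big(H_s(Q_k,V_\cU),\cO_C/p\big).
\]
But this homomorphism takes a value in $\F_p^\times$, which is a contradiction.
\end{proof}

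Let $\chi$ be the tautological character of $Z=1+p\Z_p$, and put $\cT=[\Omega/Q]\times BZ$. In the rest of this section, $R_0$ is the deformation ring of $\Gamma$ in characteristic $p$.

\begin{lemma}\label{lem:tower}
There are an $\Sn_n$-torsor over $\cT$ and an equivariant map from it to $\Spf R_0$ with the following property. The pullback of the universal deformation to the sheaf $\cO^\flat$ on $\cT$ is
\[
\chi\otimes\big(\mu_{p^\infty}\oplus(\Lambda\otimes\Q_p/\Z_p)\big).
\]
\end{lemma}
\begin{proof}
We use the theory of vector bundles on the Fargues--Fontaine curve \cite[Ch.~II and III]{FS}. Let $\Spa(R,R^+)$ be an affinoid perfectoid space over $C^\flat$, with curve $X$. The untilt gives an exact sequence $0\to\cO(-1)\to\cO\to\cO_{R^\sharp}\to0$. It identifies the sheaf $H^1(X,\cO(-1))$ with $\mathbb A^1_C/\Q_p$, and we have $H^0(X,\cO(-1))=0$. So $[\Omega/Q]$ carries an extension
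\[
0\to\Lambda\otimes\cO\to\mathcal E\to\cO(1)\to0 .
\]
By the definition of $\Omega$, at no geometric point does this split after pushout along a nonzero map $\Lambda\to\Q_p$. Hence at every geometric point $\mathcal E$ has positive slopes. Having degree one and rank $n$, it is isomorphic to $\cO(1/n)$ there.

We have $\det(\chi\otimes\mathcal E)=\chi^n\otimes\det\Lambda\otimes\cO(1)$. The isomorphisms $\cO(1/n)\cong\chi\otimes\mathcal E$ whose determinant is a unit, with respect to this identification, form an $\Sn_n$-torsor over $\cT$. On this torsor we obtain a map
\[
\chi\otimes\Lambda\longrightarrow H^0(X,\cO(1/n))=\widetilde\Gamma(R^+)
\]
to the universal cover of $\Gamma$, which is injective at geometric points.

Weinstein \cite[Thm.~2.7.3]{Wei} shows that a deformation of $\Gamma$ with a Drinfeld structure of infinite level is the same as $n$ points of $\widetilde\Gamma$ whose determinant is such a structure on $\bigwedge^n\Gamma$. In characteristic $p$, zero is such a structure on $\bigwedge^n\Gamma$. So we can append $0$ to a basis of $\chi\otimes\Lambda$. This gives a deformation $G$ over $R^+$, independent of the basis and equivariant for $\Sn_n$. It comes with a map $\chi\otimes\Lambda\to T_pG$. At geometric points of $\Spa(R,R^+)$ this map is injective, and it is surjective because it is part of a Drinfeld structure.

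So $G_R$ is ordinary, with \'etale part $\chi\otimes\Lambda\otimes\Q_p/\Z_p$. It splits canonically because $R$ is perfect. Finally, $\delta(G)^{-1}$ is pulled back from the reduced norm on $\Sn_n$, so it equals $\chi^n\otimes\det\Lambda$. This forces the multiplicative part to be $\chi\otimes\mu_{p^\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:detect}]
Suppose that $\partial(v_1w)=0$. Reducing modulo $p$ and restricting to $\Sn_n$, we get
\[
h_0w+v_1\beta w=0\quad\text{in }H^{2p-1}(\Sn_n,\omega^{p-1}\otimes R_0),
\]
where $h_0$ is the reduction of $\partial v_1$. The rings of continuous functions $C(\Sn_n^k,R_0)$ are henselian along the maximal ideal of $R_0$. So the class $w$ in this relation agrees with the one pulled back from $\M_n$ along the universal deformation.

Pull the relation back to $\cT$ using Lemma~\ref{lem:tower}. There $v_1$ is invertible. By the calculation at height one, $h_0=v_1\sigma$ for a generator $\sigma$ of $H^1(Z)$. The class $w$ becomes $w_0+\sigma w_1$, where $w_0,w_1\in H^*(GL_r(\Z_p))$ and $w_0$ is the restriction in the statement. Since $\beta\sigma=0$, we conclude that
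\[
\beta w_0+\sigma(w_0-\beta w_1)=0\quad\text{in }H^{2p-1}(\cT,\cO^\flat).
\]
The coefficient of $\sigma$ therefore vanishes in $H^{2p-2}([\Omega/Q],\cO^\flat)$. By Lemma~\ref{lem:inj}, we have $w_0=\beta w_1$, contrary to the hypothesis.
\end{proof}

\section{The Gross--Hopkins dual}\label{sec:top}

We first use Theorem~\ref{thm:stable} to classify the oriented lines on $\M_\infty$.

\begin{prop}\label{prop:class}
The map $(sl_1S)^Y\to R\Gamma(\M_\infty,sl_1E)$ induced by $\nu$ and the unit is an equivalence.
\end{prop}
\begin{proof}
Let $MU^\bullet$ be the $p$-complete Amitsur complex of $MU$, and put $E^\bullet=\tau_{\geq0}E\otimes MU^\bullet$. Filter $sl_1MU^\bullet$ and $sl_1E^\bullet$ by their termwise Postnikov towers. The layers are the groups $\pi_{2t}$ for $t\geq1$.

The ring $\tau_{\geq0}E$ is complex orientable, so $\pi_{2t}E\to\Tot\pi_{2t}E^\bullet$ is an equivalence. Hence $sl_1E\simeq\Tot sl_1E^\bullet$.

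The complex $C(t)=\Tot\pi_{2t}MU^\bullet$ has cohomology in degrees at most $t$. So $\Tot sl_1MU^\bullet$ is connected. Passing to infinite loop spaces and using $S\simeq\Tot MU^\bullet$, we see that it is $sl_1S$.

The map in the statement is therefore the limit of a map of towers. On the layers it is a suspension of
\[
C(t)^Y\longrightarrow R\Gamma(\M_\infty,\pi_{2t}E).
\]
Both sides are $p$-complete, and modulo $p$ this is the equivalence of Theorem~\ref{thm:stable}.
\end{proof}

\begin{theorem}\label{thm:D}
On $\M_h$ there is an equivalence of lines
\[
\D\simeq\Sigma^{-h}E\otimes S\langle\delta\rangle^{-1}\otimes\theta(\nu)^{-1}.
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:D}(b), the lines $\Sigma^h\D\otimes S\langle\delta\rangle$ assemble to a line $\cL$ on $\M_\infty$. They are oriented by Lemma~\ref{lem:D}(a). By Lemma~\ref{lem:D}(c), successive orientations differ by constants, so we can rescale them inductively to be compatible. Proposition~\ref{prop:class} now gives a class $\xi\colon Y\to BSL_1S$ with $\cL\simeq E\otimes\xi(\nu)^{-1}$. We must show that $\xi=\theta$.

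Let $X$ be the classifying space of the discrete group $GL_r(\Z_p)$, for any $r$. Define
\[
a\colon\M_\infty\times X\to\M_\infty,\qquad (G,\Lambda)\mapsto G\oplus(\Lambda\otimes\Q_p/\Z_p).
\]
We have $a^*\delta=\delta\otimes\det\Lambda^\vee$. So Lemma~\ref{lem:D}(b) gives an equivalence
\[
a^*\cL\simeq\cL\otimes\theta(\Lambda^\vee)^{-1}
\]
on each $\M_h\times X$. The compatibility with direct sums shows that these commute with stabilization in $h$, up to constant signs, which can be removed inductively. By Lemma~\ref{lem:D}(c), the resulting equivalence on $\M_\infty\times X$ preserves orientations after rescaling by an element of $\Z_p^\times$.

Apply the functor $(-)^X$ to Proposition~\ref{prop:class} and use \eqref{eq:add}. We obtain the identity
\[
\xi(y+[\Lambda^\vee]-r)=\xi(y)+\theta(\Lambda^\vee)\quad\text{in }[Y\times X,BSL_1S].
\]
Setting $y=0$ shows that $\xi$ and $\theta$ agree on $X$. This holds for all $r$, so $\xi=\theta$.
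\end{proof}

To pass from $\D$ to $I_n$ we use Poincar\'e duality in the following form. Let $N$ be a $p$-power torsion spectrum with a smooth action of $\G_n$. The homotopy orbits $N_{h\G_n}$ are given by the left adjoint of inflation. There is a natural norm map
\[
N_{h\G_n}\longrightarrow(N\otimes S^{\g})^{h\G_n},
\]
which is an equivalence when $N$ is coinduced from the trivial group. For a torsion-free open normal subgroup this is the duality theorem, and one composes it with the norm map of the finite quotient. The dualizing sphere was studied in \cite{BGHS}, and its identification with $S^\g$ is the main theorem of \cite{ClL}.

\begin{theorem}\label{thm:P}
For $p$ odd, $P_n\simeq\Th(\theta(\g)\otimes\theta(\nu)^{-1})$.
\end{theorem}
\begin{proof}
Let $\D_n$ be the invertible spectrum corresponding to the restriction of $\D$ to $\cH_n$. We have $\Gamma_\fa E_n=M_nE_n$, and the trace identifies $I\otimes SW(\F_{p^n})$ with $F(SW(\F_{p^n}),I)$. Totalizing the definition of $\D$ over the \v Cech nerve of $\Spec\F_{p^n}\to\cH_n$ therefore gives
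\[
\D_n\simeq F_{\G_n}(M_nE_n,I)\simeq F\big((M_nE_n)_{h\G_n},I\big).
\]

By the theorem of Hopkins and Ravenel, $L_nS$ lies in the thick tensor ideal generated by $E_n$. So $M_nE_n$ lies in the thick subcategory generated by coinduced objects, and the norm map is an equivalence for it. Thus $(M_nE_n)_{h\G_n}\simeq M_n\Th(S^\g)$, and
\[
I_n\simeq\Th(S^\g)\otimes\D_n .
\]

The representation $\g$ has trivial determinant, so $S^\g=\Sigma^{n^2}\theta(\g)$. On $\cH_n$, the character $\delta^{-1}$ is $\det$ times a character pulled back from $\Spec\F_p$. The sphere of the latter becomes trivial after tensoring with $SW$. So $\Th(S\langle\delta\rangle^{-1})$ is the determinant sphere of \cite{BBGS}. The result follows from Theorem~\ref{thm:D}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $p$ be odd, and put $\xi=\theta(\g)-\theta(\nu)\in(\Sigma sl_1S)^0(\cH_n)$. On $\cH_n$, the isocrystal $\End M$ is the one associated with the local system $\g[1/p]$. So the image of $\xi$ under \eqref{eq:range} is $\bar\theta(\End M)-\bar\theta(M)$.

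Suppose that $p>2n$. This image is zero by Theorem~\ref{thm:classes}(a). The cohomological dimension of $\cH_n$ is $n^2+1$, which is less than $2p(p-1)-2$. So \eqref{eq:range} is injective on the cohomology of $\cH_n$, and $\xi=0$. By Theorem~\ref{thm:P}, the spectrum $P_n$ is trivial.

Suppose that $p<2n-1$, and let $w=q(\End M)-q(M)$. We use the towers from the proof of Proposition~\ref{prop:class}. For $0<t<p-1$, the complex $C(t)$ is acyclic. So is $R\Gamma(\G_n,\pi_{2t}E_n)$, because of the central subgroup $\mu_{p-1}$. Moreover, $C(p-1)$ is $\Z/p$ in cohomological degree one, generated by $\alpha_1=\partial v_1$. It follows that the image of the oriented line $E\otimes\xi$ in
\[
\pi_{-1}R\Gamma(\cH_n,\tau_{\leq2p-2}sl_1E)=H^{2p-1}(\G_n,\pi_{2p-2}E_n)
\]
is a unit multiple of $\partial(v_1w)$. This is nonzero by Theorems~\ref{thm:classes}(b) and \ref{thm:detect}. We have $H^0(\G_n,\pi_0E_n)=\Z_p$ \cite{BG}, so any trivialization of this line could be rescaled to preserve the orientation. Hence $P_n$ is nontrivial.

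Finally, for $p=2$ we recall the argument of \cite{HLS}. It is shown there that $I_nE_n^{hC_2}\simeq\Sigma^{n+4}E_n^{hC_2}$, and that the Picard group of $E_n^{hC_2}$ is cyclic of order $2^{n+2}$, generated by the suspension. The Spanier--Whitehead dual of $E_n^{hC_2}$ is $\Sigma^{-n^2}E_n^{hC_2}$ \cite{BGHS}. The determinant sphere shifts $E_n^{hC_2}$ by $0$ or $\pm2$. So $P_n$ shifts it by $2n+4+e$, for some $e\in\{0,\pm2\}$. For $n\geq2$, this is nonzero modulo $2^{n+2}$.
\end{proof}

\end{document}
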